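# Directed low-diameter decompositions need superlogarithmic loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every $n$-vertex digraph has a low-diameter decomposition with loss $O(\log n\log\log n)$. It has been open whether loss $O(\log n)$ is possible, as it is in undirected graphs. We show that it is not: some digraphs require loss $\Omega(\log n\,(\log\log n)^{1/40})$. The same construction shows that the $\log\log$ factor in Seymour's 1995 theorem on fractional cycle packing cannot be removed. It also shows that the Erdős–Pósa function of directed cycles is not $O(k\log k)$.

## 1. Introduction

For a digraph $D$, let $\tau(D)$ be the minimum size of a feedback vertex set. Let $\tau^*(D)$ be its fractional relaxation, which equals the fractional cycle packing number.

A *low-diameter decomposition* (LDD) of an unweighted digraph, with diameter $\Delta$ and *loss* $\alpha$, is a random set of deleted arcs with two properties. Each arc is deleted with probability at most $\alpha/\Delta$. Any two vertices that remain strongly connected are within distance $\Delta$ of each other, in both directions, in the original digraph.

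### Previous results

* **Decompositions.** Bernstein, Nanongkai and Wulff-Nilsen [2] obtained loss $O(\log^2 n)$. Bringmann, Fischer, Haeupler and Latypov [3] obtained $O(\log n\log\log n)$, which remains the best bound [1], and raised the question of loss $O(\log n)$. The best lower bound was $\Omega(\log n)$, inherited from undirected graphs. Haeupler, Hladík, Wang and Zhang [7] suggested that the extra factor might be necessary.
* **Feedback sets.** Seymour [10] proved $\tau=O(\tau^*\log\tau^*\log\log\tau^*)$, and Even, Naor, Schieber and Sudan [6] made this algorithmic. The best lower bound was $\Omega(\tau^*\log\tau^*)$, from the expander examples of Alon and Seymour in [10].
* **Disjoint cycles.** An undirected graph without $k$ disjoint cycles has a feedback vertex set of size $O(k\log k)$ [5]. For digraphs, Reed, Robertson, Seymour and Thomas [9] proved a finite bound, and a polynomial bound was recently announced [4]. The best lower bound was $\Omega(k\log k)$.

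### New results

Write $\Psi(N)=\log N\,(\log\log N)^{1/40}$. Logarithms and entropies are in base 2.

**Theorem 1.** For every large $N$ there are a digraph $D$ with $n\le N$ vertices and a number $g\ge3$ such that every directed cycle of $D$ has length at least $g$ and
$$\tau(D)=\Omega\big(\Psi(N)\,n/g\big).$$

**Corollary 2.** For all large $N$ and $k$:

1. Some unweighted digraph on at most $N$ vertices requires LDD loss $\Omega(\Psi(N))$ for some $\Delta$.
2. Some digraph on at most $N$ vertices has $\tau/\tau^*=\Omega(\Psi(N))$.
3. Some digraph has $\tau^*<k$, and hence no $k$ disjoint cycles, but has $\tau=\Omega(k\Psi(k))$.

*Proof.* Giving each vertex weight $1/g$ shows $\tau^*(D)\le n/g$, which proves (2). For (3), take $N=k$ and $\lfloor (k-1)g/n\rfloor$ disjoint copies of $D$.

For (1), apply the theorem with $\lfloor\sqrt N/2\rfloor$. Replace each vertex by a directed path with $n$ arcs, entered at its start and left at its end. The result has at most $2n^2$ arcs and no cycle shorter than $ng$. With $\Delta=\lfloor ng/3\rfloor$, an LDD must destroy every cycle, so it deletes at least $\tau(D)$ arcs. Hence $2n^2\alpha/\Delta\ge\tau(D)$. ∎

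Thus the optimal loss and the worst-case integrality gap are both $\log n\,(\log\log n)^{\Theta(1)}$. We have not optimized the exponent. Its value between $1/40$ and $1$ remains open.

### Method

Pachocki, Roditty, Sidford, Tov and Vassilevska Williams [8] cluster a digraph by a race between exponential random variables. They bound the depth of their recursion by forcing volume to drop by a constant factor at each step. They use these ideas to build roundtrip covers, and both have loose analogues in our lower bound proof.

An exponential race turns any small feedback set of our digraph into a hierarchical clustering (Section 4). An entropy argument shows that this clustering must separate opposite faces of certain cubes (Section 5). We then show that a cheap hierarchy cannot do so (Sections 6–8). There, volume halving bounds the number of significant splits.

We borrow ideas from Schulman's tree codes, the min-hash sketches of Cohen and Broder, scale selection in quantitative differentiation, and Maurey–Pisier interpolation. The proof relies only on textbook facts.

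## 2. Parameters and the cube proposition

Let $G$ be a large power of two. All asymptotics are as $G\to\infty$, with absolute implied constants. Put
$$m=G^{36},\qquad S=G^{40},\qquad M=2^S,\qquad \sigma=2^{-M^6},\qquad q=M/\sigma .$$
For $i\in[M]$ define a norm on $\mathbb R^M$ by
$$\|u\|_{(i)}=\max_{a\le i}\ \sum_{l\ge a}\frac{|u_l|}{l-a+1}.$$
These norms increase with $i$. The unit vectors satisfy $\|e_l\|_{(i)}=1/(l-i+1)$ for $l\ge i$, and the all-ones vector satisfies $\|\mathbf 1\|_{(i)}\le S$.

Let $\Omega=[0,1]^M$. Let $\hat x$ be $x$ with each coordinate clamped to $[1/4,3/4]$. Points are ordered coordinatewise. *Labels* are vectors in $\mathbb Z^M$, ordered lexicographically, and the subscript $\le i$ selects the first $i$ entries.

**Proposition 3.** Suppose $\pi:\mathbb R^M\to\mathbb Z^M$ and $X\subseteq\mathbb R^M$ satisfy:

* **(C1)** The map $\pi$ is nondecreasing. Both $\pi(x)$ and $1_X(x)$ depend only on $(\lfloor q\hat x_l\rfloor)_{l}$.
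* **(C2)** If $x,y\notin X$ and $\|(y-x)_+\|_{(i)}\le\sigma$, then $\pi_{\le i}(y)\le\pi_{\le i}(x)$.
* **(C3)** $\operatorname{vol}(X\cap\Omega)\le\sigma MG/S$.

Let $\mu_j^0$ and $\mu_j^1$ be the laws of $\pi_{\le j}$ at a uniform point of the faces $x_j=0$ and $x_j=1$ of $\Omega$. Then
$$\frac1M\sum_j d_{TV}(\mu_j^0,\mu_j^1)=O(G^{-1/2}).$$

Think of $X$ as thick walls between clusters. Counting crossings of coordinate lines would give such a conclusion only for volume $o(\sigma M/S)$. The extra factor $G$ in (C3) is the gain in Theorem 1. We first deduce the theorem from the proposition.

## 3. The digraph

Fix an integer $d\ge M^8$. Let $\Gamma$ be the Cayley graph of $\mathbb Z$ with generators $\mathcal E=\{\pm2^a:0\le a<d\}$. Write $|z|_\Gamma$ for word length.

**Lemma 4.** There is a lattice $\Lambda\subseteq\mathbb Z^M$ of index at most $2^{(d/100+1)M}$ with the following property. If the first nonzero coordinate of $\lambda\in\Lambda$ has index $a\le M/2$, then
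$$\sum_{l\ge a}\frac{|\lambda_l|_\Gamma}{l-a+1}=\Omega(dS).$$

*Proof.* Choose distinct primes $p_1,\dots,p_M\in[2^{d/100},2^{d/100+1}]$. Define $\Lambda$ by the congruences
$$\sum_{l\le i}A_{il}\lambda_l\equiv0\pmod{p_i}\qquad(i\in[M]),$$
where the $A_{il}$ are independent uniform residues.

Fix $a$ and $k\ge400$ with $a+k-1\le M$. Consider tuples $(\lambda_a,\dots,\lambda_{a+k-1})$ with $\lambda_a\neq0$ and total word length at most $\varepsilon kd$. For a small absolute constant $\varepsilon$, their number is at most
$$\binom{2kd+\lfloor\varepsilon kd\rfloor}{\lfloor\varepsilon kd\rfloor}\le2^{kd/400}.$$
The absolute value of $\lambda_a$ is at most $2^{2d}$, so at most 200 of the primes divide it. Such a tuple, preceded by zeros, therefore satisfies congruences $a,\dots,a+k-1$ with probability at most $2^{-kd/200}$.

The expected number of surviving tuples, over all $a$ and $k$, is at most $M^22^{-d}<1$. Fix $\Lambda$ with none. Summation by parts bounds the sum in the lemma below by $\sum_{k=400}^{M/2}\varepsilon kd/(k(k+1))=\Omega(dS)$. ∎

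View $\Gamma$ as a metric graph with edges of length 1. Let $Y=\mathbb Z\times\mathcal E\times\{0,\dots,q-1\}$. An element $y=(z,e,k)$ has *height*
$$\operatorname{ht}(y)=\widehat{k/q}-\tfrac14\in[0,\tfrac12].$$
Its *position* is the point at distance $\operatorname{ht}(y)$ from $z$ along the edge to $z+e$. Define the *climb* from $y$ to $y'$ by
$$\operatorname{cl}(y,y')=\tfrac12\big(\operatorname{dist}(y,y')+\operatorname{ht}(y')-\operatorname{ht}(y)\big)\ge0 .$$
The climb satisfies the triangle inequality and vanishes between elements with the same position. It equals $(\operatorname{ht}(y')-\operatorname{ht}(y))_+$ when $y$ and $y'$ share $(z,e)$.

For $x,x'\in Y^M$, write $x\to_i x'$ if
$$\big\|(\operatorname{cl}(x_l,x'_l))_l\big\|_{(i)}\le2\sigma .$$
This relation is reflexive, and it implies $x\to_l x'$ for all $l\le i$.

Put $\ell=4^d$. Define an infinite digraph $\tilde D$ as follows.

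* Its vertices are the pairs $(x,t)\in Y^M\times\mathbb Z^M$ with $0\le t_l-\ell z_l<\ell^2$ for all $l$, where $z_l$ is the first component of $x_l$.
* For each $i\le M/2$, there is an arc of *type* $i$ from $(x,t)$ to $(x',t')$ whenever $x\to_ix'$, $t'_{<i}=t_{<i}$ and $t'_i>t_i$.

The lattice acts freely on $\tilde D$ by $(x,t)\mapsto(x+\lambda,t+\ell\lambda)$, where $\lambda$ translates the components $z_l$. Let $D=\tilde D/\Lambda$, with parallel arcs merged. It has
$$n=[\mathbb Z^M:\Lambda]\,(2dq\ell^2)^M\le2^{5dM}$$
vertices.

**Lemma 5.** Every directed cycle of $D$ has length at least $g$, for some $g=\Omega(dS/\sigma)$.

*Proof.* A cycle lifts to a path from $(x,t)$ to $(x+\lambda,t+\ell\lambda)$ with $\lambda\in\Lambda$. If $i$ is the least type on the path, then $\lambda_i>0$. So the first nonzero coordinate of $\lambda$ has index $a\le i$.

On every arc of the path, the sum of the climbs with weights $1/(l-a+1)$, for $l\ge a$, is at most $2\sigma$. The total climb in coordinate $l$ is at least $(|\lambda_l|_\Gamma-1)/2$. Apply Lemma 4. ∎

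## 4. From a feedback set to a clustering

For $t\in\mathbb Z^M$, the *slice* at $t$ is the set of $x$ such that $(x,t)$ is a vertex. In a slice, each $z_l$ ranges over $\ell$ consecutive integers, and the other components are unrestricted.

**Lemma 6.** Suppose $D$ has a feedback vertex set $W$ of size $pn$. Then in some slice we can declare all but a $4p+\sigma$ fraction of the points *good*, and give the good points labels $L(x)\in\{-n,\dots,0\}^M$, so that:

* **(L1)** If $x,x'$ are good and $x\to_ix'$, then $L_l(x')\le L_l(x)$ for all $l\le i$.
* **(L2)** If $x$ and $x+\lambda$ are good, and the first nonzero coordinate of $\lambda\in\Lambda$ has index $j\le M/2$, then $L_j(x)\ne L_j(x+\lambda)$.

*Proof.* Number $D-W$ in topological order using integers in $[n]$, and lift the numbering to $\tilde D$. Let $O_i(x,t)$ be the least number of a surviving vertex $(x,t')$ with $t'_{\le i}=t_{\le i}$. It is undefined if there is no such vertex. For $1\le i\le M/2$, whenever both sides are defined,
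$$O_i(x,t)<O_i(x',t+se_i)\qquad\text{if }x\to_ix'\text{ and }s>0. \tag{1}$$

Give the integers in $[n]$ independent exponential variables of rate 1. The *winner* of an interval is its element with the least variable. Moving either endpoint of an interval to the right cannot move the winner to the left. Two intervals $I,I'$ have different winners with probability $|I\triangle I'|/|I\cup I'|$.

For a vertex $(x,t)$ and an index $i\le M/2$, write $o_s=O_i(x,t+se_i)$. Call the vertex good if it survives and, for every $i\le M/2$:

* the values $o_0,o_1,o_\ell,o_{\ell+1}$ are defined, and
* the intervals $(o_0,o_\ell]$ and $(o_1,o_{\ell+1}]$ have the same winner.

Let $L_i$ be the negative of this winner. Put $L_i=0$ for $i>M/2$.

For (L1), use (1) to compare the first interval of $x$ with the second interval of $x'$. For (L2), assume by symmetry that $\lambda_j>0$. The first interval of $x+\lambda$ ends at $O_j(x,t+\ell(1-\lambda_j)e_j)\le O_j(x,t)$. It is therefore disjoint from the first interval of $x$.

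We now count the vertices of $D$ that are not good. The sets on which $O_{i-1}$ is defined but $O_i$ is not are disjoint subsets of $W$. Shifting $t_i$ is injective and does not change $O_{i-1}$. So each of the shifts $s=1,\ell,\ell+1$ loses at most a fraction $p$, summed over $i$, apart from shifts that leave the vertex set. Those lose a fraction $O(M/\ell)$, and $W$ itself loses $p$.

To bound changes of winner, fix $i$ and split each line in the $t_i$ direction into runs of $\ell$ vertices. At a position $s$ where all four values are defined, the winners differ with probability
$$\frac{o_{s+1}-o_s}{o_{s+\ell+1}-o_s}+\frac{o_{s+\ell+1}-o_{s+\ell}}{o_{s+\ell+1}-o_s}.$$
Let $s_0$ be the first such position in a run, and put $o^*=o_{s_0+\ell+1}$. The first fraction is at most $\ln\frac{o^*-o_s}{o^*-o_{s+1}}$. These logarithms sum to at most $\ln n$ over the run. The second fraction is symmetric.

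The expected fraction of vertices that are not good is thus at most $4p+O(M\ln n/\ell)\le4p+\sigma$. All slices have the same size, so some outcome of the race and some slice satisfy this bound. ∎

## 5. Proof of Theorem 1

We use the following inequality for a finitely supported integer random variable $Z$ with law $P$:
$$\sum_{a=0}^{d-1}\sum_z\min\{P(z),P(z+2^a)\}\le H(Z). \tag{2}$$
To prove it, split a residue class modulo $2^a$ into two classes modulo $2^{a+1}$, of masses $p_0$ and $p_1$. The class contributes at most $2\min(p_0,p_1)$ to term $a$. This is at most $p_0+p_1$ times the binary entropy of the split. So term $a$ is at most $H(Z\bmod2^{a+1}\mid Z\bmod 2^a)$, and the chain rule gives (2).

**Claim.** For a small absolute constant $c>0$, we have $\tau(D)>c\,\sigma M(G/S)\,n$.

Suppose not, and take the slice from Lemma 6. The fraction of its points that are not good is at most $5c\sigma MG/S=o(1)$. Write a uniform point of the slice as $(z,e,k)$, where each component is a vector of length $M$. A *cube* is obtained by fixing $(z,e)$.

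In each cube, associate with $u\in\mathbb R^M$ the height vector $(\lfloor q\hat u_l\rfloor/q-1/4)_l$. Put $u\in X$ if no good point of the cube has these heights. Let $\pi(u)$ be the largest label of a good point of the cube whose heights are at most those of $u$. If there is no such point, use $-(n+1)\mathbf 1$.

By (L1), $\pi$ extends $L$, and (C1) holds. Rounding changes the norms by at most $M/q=\sigma$, so (C2) holds too. By Markov's inequality, (C3) holds in all but a $5c$ fraction of the cubes. Every point of the slice now has a label $\pi$.

Let $U_j=(z_l,e_l)_{l\ne j}$ list the cube data outside coordinate $j$. Let $\bar H$ be the average of $H(z_j\mid\pi_{\le j},U_j)$ over $j\le M/2$. We derive contradictory bounds on $\bar H$.

*Upper bound.* Let $\varrho=z\bmod\Lambda$ and $\Theta=(e,k,1_{\rm good})$. By (L2), at a good point the data $(\pi_{\le j},z_{<j},\Theta,\varrho)$ determine $z_j$. Since $\log\ell=2d$,
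$$H(z_j\mid\pi_{\le j},z_{<j},\Theta)\le I(z_j;\varrho\mid\pi_{\le j},z_{<j},\Theta)+o(d).$$
The information terms sum to at most $H(\varrho)\le(d/100+1)M$, by the chain rule for the sequence $\Theta,\pi_1,z_1,\pi_2,z_2,\dots$. Also $H(\Theta)\le M\log(2dq)+1=o(d)$. Hence $\bar H\le d/50+o(d)$.

*Lower bound.* Fix $j$ and $U_j$. Consider the cube with $z_j=y$ and $j$-th generator $b$. Let $\mu^0(y,b)$ and $\mu^1(y,b)$ be the laws of $\pi_{\le j}$ in this cube, given $k_j<q/4$ and given $k_j\ge3q/4$ respectively.

Write $\approx$ when the total variation distance, averaged over all parameters including $j$ and $U_j$, is $O(c)+o(1)$. We may ignore the $o(1)$ fraction of pairs $(y,b)$ with $y+b$ out of range. Proposition 3 gives $\mu^0(y,b)\approx\mu^1(y,b)$. By (L1), good points with the same positions have the same label, so
$$\mu^0(y,b)\approx\mu^0(y,b'),\qquad \mu^1(y,b)\approx\mu^1(y+b,-b).$$
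Thus the average $\mu(y)$ of $\mu^0(y,b)$ over $b$ satisfies $\mu(y)\approx\mu(y+2^a)$.

Condition on $k_j<q/4$, apply (2) to $z_j$ given $(\pi_{\le j},U_j)$, and average. For small $c$, the left side is $(1-O(c)-o(1))d\ge d/2$. The event $k_j<q/4$ has probability $1/4$, so $\bar H\ge d/8$. This contradiction proves the claim.

The claim and Lemma 5 give $\tau(D)\,g/n=\Omega(dMG)$. Given $N$, take the largest power of two $G$ with $5M^9\le\log N$, and put $d=\lfloor\log N/(5M)\rfloor$. Then $n\le N$, $dM=\Omega(\log N)$ and $\log\log N=O(G^{40})$. Theorem 1 follows. ∎

## 6. A boundary measure

The rest of the paper proves Proposition 3. In probabilities, $x$ is uniform in $\Omega$.

Call a function *flat* if it depends only on the clamp of its argument to $[1/8,7/8]^M$. Any function of the values of $\pi$ and $1_X$ at offsets of $\ell_\infty$ norm at most $1/8$ is flat. For flat $\psi\ge0$, enlarging one coordinate at a time gives
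$$\int_{\prod_l[-|v_l|,\,1+|v_l|]}\psi\ \le\ e^{8\|v\|_1}\int_\Omega\psi. \tag{3}$$
So a shift of bounded $\ell_1$ norm increases the probability of a flat event by at most a constant factor. We use this without further comment.

For $v\ge0$, call $x$ *$v$-thin* if $\pi(x-v)<\pi(x)<\pi(x+v)$. Write $\mathbf 1_\beta$ for the indicator vector of a nonempty set $\beta\subseteq[M]$.

**Lemma 7.** Suppose $r_0\le1/8$ and $\Pr[\pi(x)\ne\pi(x+r_0\mathbf 1_\beta)]\le\Phi r_0$. Then
$$\sum_r r^{-1}\Pr[x\text{ is }r\mathbf 1_\beta\text{-thin}]=O(\Phi),$$
where $r$ runs over the powers of two in $[r_0,1/|\beta|]$.

*Proof.* On a line parallel to $\mathbf 1_\beta$, the level sets of $\pi$ are intervals. If an interval of length $a$ contains an $r\mathbf 1_\beta$-thin point of $\Omega$, then $a\le2r$ and the interval lies in $\Omega+[-1,1]\mathbf 1_\beta/|\beta|$. Its contribution to the sum is at most
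$$a\sum_{r\ge\max(r_0,a/2)}r^{-1}\le4\min(a,r_0)/r_0 .$$
Its final portion, of length $\min(a,r_0)$, consists of points with $\pi(x)\ne\pi(x+r_0\mathbf 1_\beta)$. Integrate over lines and apply (3). ∎

Take $\beta=[M]$ and $r_0=\sigma/M$. By (C1) and (C2), the labels at $x$ and $x+r_0\mathbf 1$ can differ only if one of the two points is in $X$. So Lemma 7 applies with $\Phi=O(M^2)$. Among the scales $2^{-k}$ with $M^5\le k\le2M^5$, there is therefore one, which we call $2h$, with $\Pr[x\text{ is }2h\mathbf 1\text{-thin}]=O(hM^{-3})$.

Call a point *exceptional* if it is in $X$ or is $2h\mathbf 1$-thin. Then
$$\Pr[x\text{ is exceptional}]=O(hM^{-3}),\qquad \Pr[\pi(x-h\mathbf 1)\ne\pi(x+h\mathbf 1)]=O(hM^2). \tag{4}$$

The next lemma assigns a type $\iota$ and a normal vector $w$ to the walls.

**Lemma 8.** There are flat functions $\iota:\mathbb R^M\to[M]$ and $w:\mathbb R^M\to\mathbb R_{\ge0}^M$, with $w=0$ outside $X$, such that
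$$\sum_lw_l\le S,\qquad w_l\le\frac1{l-\iota+1}\quad(l\ge\iota). \tag{5}$$
Moreover, the following holds for each $u$ with $\|u\|_\infty\le1$ and almost every $x$. Suppose $x$ and $x+hu$ are not exceptional, and $\pi(x)<\pi(x+hu)$ with first difference at index $i$. Then $\iota=i$ on the segment between them, and
$$\int_0^h w(x+su)\cdot u\,ds=\sigma .$$

*Proof.* For $a\in\mathbb Z^i$ put
$$\varphi_{i,a}(y)=\min\Big\{\sigma,\ \inf\{\|(\hat y-\hat x)_+\|_{(i)}:x\notin X,\ \pi_{\le i}(x)\le a\}\Big\}.$$
This function is nondecreasing and 1-Lipschitz for $\|\cdot\|_{(i)}$. Outside $X$ it equals $0$ where $\pi_{\le i}\le a$, and by (C2) it equals $\sigma$ elsewhere. So its gradient vanishes almost everywhere outside $X$.

Let $\iota(y)$ be the first index at which $\pi(y-h\mathbf 1)$ and $\pi(y+h\mathbf 1)$ differ, or $M$ if they agree. For $y\in X$, put $w(y)=\nabla\varphi_{i,a}(y)$ with $i=\iota(y)$ and $a=\pi_{\le i}(y-h\mathbf 1)$, if this gradient exists. In all other cases put $w(y)=0$. The Lipschitz property gives (5).

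Now let $x'=x+hu$ be as in the statement. Neither point is thin, so $\pi(x-2h\mathbf 1)=\pi(x)$ and $\pi(x'+2h\mathbf 1)=\pi(x')$. By monotonicity, every $y$ on the segment has $\pi(y-h\mathbf 1)=\pi(x)$ and $\pi(y+h\mathbf 1)=\pi(x')$. The same function $\varphi_{i,a}$ is therefore used along the whole segment, and it rises from $0$ to $\sigma$. ∎

Let $\nu$ be $\sigma^{-1}$ times Lebesgue measure on $X\cap\Omega$. Its total mass is $|\nu|\le MG^{-39}$.

Consider a walk from $x+v$ to $x+v+su$ in steps $hu$, where $\|u\|_\infty\le1$ and $\|v\|_1+s\|u\|_1=O(1)$. Let $I\subseteq[M]$. By Lemma 8, (3) and (4), the expected number of steps at which $\pi$ increases with first difference in $I$ is
$$O(s)\Big(\int_{\iota\in I}(w\cdot u)_+\,d\nu+M^{-3}\Big). \tag{6}$$

## 7. Blocks of earlier coordinates

Put $K_c=2^{cm}$. For each *class* $0\le c<G^4$, let $\mathcal B_c$ partition $\mathbb Z$ into intervals of length $K_c$. Use a common offset, so that the partitions are nested.

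Let $\beta^c(i)\in\mathcal B_c$ be the interval containing $i$. Put
$$d_c(i)=\max\beta^c(i)-i+1,\qquad Q(i)=\sum_c\ln\frac{K_c}{d_c(i)} .$$
Under a uniform offset, each summand has mean at most 1. Fix an offset with $\int Q(\iota)\,d\nu\le G^4|\nu|$.

For $j\in[M]$, call $\beta\in\mathcal B_c$ admissible if $j-\max\beta\ge K_{c+1}$. The *blocks for $j$* are the maximal admissible intervals that meet $[M]$, intersected with $[M]$. They partition $\{i\in[M]:i\le j-2^m\}$, and their classes are nonincreasing from left to right.

For a block $\beta$ of class $c$, let $k_\beta$ be the largest power of two not exceeding $j-\max\beta$. Admissibility and maximality give
$$K_{c+1}\le k_\beta\le K_{c+2},\qquad k_\beta\le j-l\le3k_\beta\quad(l\in\beta).$$
Define
$$\rho_\beta=\frac1{mk_\beta},\qquad\delta_\beta=G^4\rho_\beta,\qquad w(\beta)=\sum_{l\in\beta\cap[M]}w_l .$$
Note that $\delta_\beta|\beta|\le2^{-m}$, and that $\delta_\beta$ is a multiple of $h$.

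For a quantity $A$ depending on $j$, **write $A\lesssim B$ if its average over $j\in[M]$ is $O(B)$.**

**Lemma 9.** With sums running over the blocks for $j$:

* **(B1)** $\int w_j\,d\nu\lesssim G$.
* **(B2)** $\sum_\beta\delta_\beta\int w(\beta)\,d\nu\lesssim G^9$.
* **(B3)** $\int_{j-2^m<\iota\le j}w_j\,d\nu+\sum_\beta\int_{\iota\in\beta}(w_j-\rho_\beta w(\beta))_+\,d\nu\lesssim G^{-3}$.
* **(B4)** $\int\big(\sum_{\beta:\min\beta>\iota}\delta_\beta^2w(\beta)^2\big)^{1/2}d\nu\lesssim G^{-31}$.
* **(B5)** $\sum_\beta\Pr[x\text{ is }\delta_\beta\mathbf 1_\beta\text{-thin}]\lesssim G^{-27}$.

*Proof.* For (B1)–(B4), fix a point with $\iota=i$ and bound the sum of the integrand over $j$. Then integrate, using $|\nu|/M\le G^{-39}$.

(B1) The sum is at most $S$.

(B2) The coefficient of $w_l$ in the sum is at most $\sum_{j>l}3G^4/(m(j-l))=O(G^8)$. So the sum is $O(G^8S)$.

(B3) Let $c$ be the largest class with $w(\beta^c(i))<m$. It exists because $w_i\le1$. If the block $\beta\ni i$ has class greater than $c$, then $w_j\le1/k_\beta\le\rho_\beta w(\beta)$, and $j$ contributes nothing. So only $i\le j\le i+3K_{c+2}$ can contribute. By (5), these contribute at most
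$$w(\beta^c(i))+\ln\frac{4K_{c+2}}{d_c(i)}=O(m+Q(i)).$$

(B4) If $i$ is in no block, the integrand is zero. Otherwise let its block $\beta$ have class $c$. Each later block $\beta'$ lies within one interval of $\mathcal B_c$. By (5), the first such interval after $\beta$ has $w$-mass at most $\ln(2K_c/d_c(i))$, and the $(s+1)$-st has mass at most $1/s$.

Blocks with $j-\max\beta'\ge k_\beta/2$ have $\delta_{\beta'}\le2\delta_\beta$. They therefore contribute $O(\delta_\beta)(1+\ln(K_c/d_c(i)))$ to the square root.

The remaining blocks are at distance at least $k_\beta/4$ from $i$, so $\delta_{\beta'}w(\beta')\le4\delta_\beta|\beta'|/k_{\beta'}$. They contribute $O(\delta_\beta)$, because $\sum_{\beta'}(|\beta'|/k_{\beta'})^2\le2^{-m}\cdot3S\le1$.

For fixed $c$, the sum of $\delta_\beta$ over $j$ is $O(G^4)$. The total is thus $O(G^4(G^4+Q(i)))$.

(B5) Fix $\beta\in\mathcal B_c$. By (6), Lemma 7 applies with $r_0=h$ and $\Phi_\beta=O(\int w(\beta)\,d\nu+M^{-3})$. A given value $\delta$ of $\delta_\beta$ occurs for at most $G^4/(m\delta)$ indices $j$. So $\beta$ contributes $O(G^4\Phi_\beta/m)$ to the sum over $j$. Each of the $G^4$ classes has $\sum_\beta\Phi_\beta=O(GM)$. ∎

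## 8. Proof of Proposition 3

We increase $x_j$ in small steps. By (B3), most walls crossed during a step can also be crossed by a tiny move in one earlier block. We use this to write the change in the label distribution as a sum of martingale differences, which largely cancel.

Put
$$\eta=G^{-11},\qquad\gamma=G^{-2},\qquad r=2\eta/G^4,\qquad B=G^{10}.$$
Fix $j$, and number its blocks $1,2,\dots$ from left to right. Write
$$f=\pi_{\le j},\qquad f_\beta=\pi_{\le\max\beta},\qquad x^+=x+\eta e_j,$$
and let $f_0$ be constant. Let $T=T(x)$ be the first block with $f_\beta(x)\ne f_\beta(x^+)$, or $\infty$ if there is none. By (6) and (B1),
$$P:=\Pr[f(x)\ne f(x^+)]\lesssim\eta G. \tag{7}$$

### 8.1 Local coordinates

Let the variables $\xi_\beta$ be uniform in $[0,1]$, independent of each other and of $x$. Define $x^\circ$ by
$$x=x^\circ+\sum_\beta\xi_\beta\delta_\beta\mathbf 1_\beta .$$
Call $\beta$ *active* if $x^\circ_l\in[0,1-\delta_\beta]$ for all $l\in\beta$. The *frame* $\omega$ consists of $(x_l^\circ)_{l\ne j}$ and the variables $\xi_\beta$ of the inactive blocks. Given $\omega$, the variable $x_j$ and the active $\xi_\beta$ are independent and uniform in $[0,1]$.

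Let $\mathcal F_\beta$ be generated by $\omega,x_j,\xi_1,\dots,\xi_\beta$. A *$\beta$-segment* is obtained by varying one active $\xi_\beta$ while fixing $\omega$, $x_j$ and the other $\xi$'s.

We first show that a crossing in block $\beta$ barely depends on the later blocks. Define
$$\zeta=\sum_\beta\Pr\big[T=\beta,\text{ and resampling the active }\xi_{\beta'},\ \beta'>\beta,\text{ changes }(f_\beta(x),f_\beta(x^+))\big].$$

**Lemma 10.** $\zeta\lesssim G^{-31}$.

*Proof.* Fix $\beta$. Give the active $\xi_{\beta'}$ with $\beta'>\beta$ independent uniform velocities $v_{\beta'}\in[-1,1]$. Move them for unit time, reflecting at 0 and 1. The final positions are an independent resample, and the joint law of positions and velocities is stationary.

Divide time into steps of length $h$. Until the pair $(f_\beta(x),f_\beta(x^+))$ first changes, we still have $T=\beta$. By stationarity,
$$\zeta\le h^{-1}\sum_\beta\Pr[T=\beta\text{ and the pair changes in the first step}].$$

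A reflection requires some $\xi_{\beta'}$ to be within $h$ of an endpoint. This event has probability $O(Mh)$ and is independent of $x$. By (4), steps with a reflection contribute $O(M^3h)$ to the bound. Steps in which $x$ or $x^+$ starts or ends at an exceptional point contribute $O(M^{-2})$.

In the remaining steps, $x$ moves to $x+hu$, where $u=\sum v_{\beta'}\delta_{\beta'}\mathbf 1_{\beta'}$. Let $y=x+su$ with $0\le s\le h$. Since $x$ and $x^+$ are not thin,
$$\pi(x)\in\{\pi(y\pm h\mathbf 1)\},\qquad \pi(x^+)\in\{\pi(y^+\pm h\mathbf 1)\}.$$
Hence $\beta=T(x)$ belongs to a set $\mathcal T(y)$ of at most four blocks, determined by $y$ alone. If $f_\beta(x)$ changes, Lemma 8, applied in one direction or the other, gives
$$1\le\frac1\sigma\int_0^h1\{\beta\in\mathcal T(y),\ \iota(y)\le\max\beta\}\,|w(y)\cdot u|\,ds .$$

Take expectations, and use stationarity to replace $y$ by $x$. The velocities are independent and centered, so
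$$\mathbb E_v|w\cdot u|\le\Big(\sum_{\beta'>\beta}\delta_{\beta'}^2w(\beta')^2\Big)^{1/2}.$$
Summing over $\beta$ and dividing by $h$ gives at most four times the integral in (B4). A change of $f_\beta(x^+)$ is handled in the same way, using $w(y^+)$ and (3). ∎

Suppose each event $A_\beta\subseteq\{T=\beta\}$ is determined by $\mathcal F_\beta$ and the pair $(f_\beta(x),f_\beta(x^+))$. Then
$$\sum_\beta\mathbb E\,\big|1_{A_\beta}-\Pr[A_\beta\mid\mathcal F_\beta]\big|\le2\zeta. \tag{8}$$
Indeed, each summand is twice the probability that $A_\beta$ holds before resampling and fails afterwards.

### 8.2 Discarding small clusters

Let $V_t$ be the law of $f$ given $\omega$, with $x_j$ set to $t$. Arrange the labels in a tree according to their prefixes $f_0,f_1,\dots$. At each node, designate one child of greatest $V_0$-mass as heavy.

A label takes a *light step* at $\beta$ if its $\beta$-prefix is not the heavy child. Call a label *shallow* if it takes at most $B$ light steps. Each light step at least halves the $V_0$-mass, so
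$$V_0(\text{not shallow})\le H(V_0)/B .$$

The active $\xi_\beta$ are independent. So $H(V_0)$ is at most the sum, over active $\beta$, of the mean entropy of $f$ on a $\beta$-segment with $x_j=0$.

Divide such a segment into steps $h\mathbf 1_\beta$, and suppose $\pi$ changes on $J$ of them. If $J=0$, the entropy is zero. Otherwise there are at most $J+1$ labels outside these steps, and at most $Mq+1$ labels in all. The entropy is then at most
$$\log(J+2)+(Jh/\delta_\beta)\log(Mq+1)\le3J .$$
Moreover,
$$\mathbb EJ\le(\delta_\beta/h)\Pr[\pi(x-h\mathbf 1_\beta)\ne\pi(x+h\mathbf 1_\beta)\mid x_j<1/4].$$
By (6) and (B2), $\mathbb EH(V_0)\lesssim G^9$. Hence $\mathbb EV_0(\text{not shallow})\lesssim G^{-1}$.

Given $\omega$ and $x_j=t$, assign to a shallow label $C$ the value $\operatorname{sign}(V_t(C)-V_{t+\eta}(C))$. Assign $0$ to all other labels. Let $F$ and $F^+$ be the values assigned to $f(x)$ and $f(x^+)$.

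We have $V_t=V_0$ for $t\le1/4$ and $V_t=V_1$ for $t\ge3/4$. Telescope from a uniform $t\in[0,\eta)$ in steps of $\eta$, and average over $\omega$. This gives
$$d_{TV}(\mu_j^0,\mu_j^1)\le\mathbb EV_0(\text{not shallow})+\eta^{-1}\mathbb E[F-F^+].$$
It remains to prove
$$\mathbb E[F-F^+]\lesssim\eta G^{-1/2}. \tag{9}$$

### 8.3 Most crossings are regular

Let $A_\beta$ be the event that all of the following hold:

* $T=\beta$;
* $\beta$ is active and $\xi_\beta\in[\gamma,1-\gamma]$;
* $f(x)$ takes at most $B$ light steps before $\beta$.

If $F\ne F^+$, then one of the two labels is shallow. So when $T=\beta$, the last condition holds automatically.

The event that $f(x)\ne f(x^+)$ but $T=\infty$ has probability $\lesssim\eta G^{-3}$, by (6) and (B3). The event that $T<\infty$ and $\xi_T\notin[\gamma,1-\gamma]$ has probability at most $2\gamma P$.

An inactive block $\beta$ has a coordinate $x_l$ within $\delta_\beta$ of 0 or 1. Given $\hat x$ and $x_j$, which determine $T$, this has probability at most $4\delta_\beta|\beta|\le4\cdot2^{-m}$. Altogether,
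$$\Pr[F\ne F^+\text{ and no }A_\beta\text{ holds}]\lesssim\eta/G. \tag{10}$$

For a given block $\beta$, write $x[s]=x+s\delta_\beta\mathbf 1_\beta$. The event $U_\beta\subseteq A_\beta$ of a *regular crossing* requires in addition:

* **(a)** $f_\beta(x[r])>f_\beta(x)$ and $f_\beta(x[-r]^+)<f_\beta(x^+)$;
* **(b)** neither $x$ nor $x^+$ is $\delta_\beta\mathbf 1_\beta$-thin.

Together these imply
$$f(x[-s])=f(x),\qquad f(x[s]^+)=f(x^+)\qquad(0\le s\le1). \tag{11}$$

**Lemma 11.** $\theta:=\sum_\beta\Pr[A_\beta\setminus U_\beta]\lesssim\eta G^{-3}$.

*Proof.* Failures of (b) are bounded by (B5). To handle (a), let $s$ be uniform in $[r/2,r]$ and independent of everything else.

Suppose $A_\beta$ holds and the first inequality in (a) fails. Then $y=x[s]$ satisfies
$$f_\beta(y)=f_\beta(x)<f_\beta(x^+)\le f_\beta(y^+),$$
so $T(y)\le\beta$.

*Case $T(y)=\beta$.* Then $f_{\beta-1}$ is constant on the box between $x$ and $y^+$. On the walk from $y$ to $x^+$, some step therefore increases $\pi$ with first difference in $\beta$. The walk has length $\eta$ and direction $e_j-(s\delta_\beta/\eta)\mathbf 1_\beta$, where $s\delta_\beta/\eta\in[\rho_\beta,2\rho_\beta]$. By (6) and (B3), this case has total probability $\lesssim\eta G^{-3}$.

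*Case $T(y)<\beta$.* Put
$$p_\beta=\Pr[T=\beta\mid\mathcal F_\beta],\qquad b_\beta=\Pr[T<\beta\mid\mathcal F_{\beta-1}].$$
Condition on $\mathcal F_\beta$, with $\beta$ active and $\xi_\beta\in[\gamma,1-\gamma]$. The coordinate $\xi_\beta+s$ of $y$ has density at most $2/r$ on $[0,1]$, and the later active coordinates are still uniform. So $T(y)<\beta$ has conditional probability at most $2b_\beta/r$. Use (8) to replace $1\{T=\beta\}$ by $p_\beta$. This case then has total probability at most
$$2\zeta+\frac2r\sum_\beta\mathbb E[p_\beta b_\beta]=2\zeta+\frac2r\sum_\beta\mathbb E[1\{T=\beta\}\,b_\beta]. \tag{12}$$

Let $\tilde T$ be the first $\beta$ with $p_\beta>1/2$, or $\infty$ if there is none. It is a stopping time, and (8) gives $\Pr[T\ne\tilde T]\le4\zeta$. Put $Z=\max_{\beta\ge0}\Pr[T\ne\tilde T\mid\mathcal F_\beta]$. Doob's inequality gives $\Pr[Z>a]\le4\zeta/a$, so
$$\mathbb EZ\le1/m+4\zeta\ln m .$$
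On the event $\tilde T\ge\beta$ we have $b_\beta\le Z$. The last sum in (12) is therefore at most $4\zeta+\mathbb EZ$. By Lemma 10, (12) is $\lesssim G^{-16}\ln m$, which is $O(\eta G^{-3})$.

If the second inequality in (a) fails, argue in the same way with $y=x[-s]$, the box between $y$ and $x^+$, and the walk from $x$ to $y^+$. ∎

### 8.4 Cancellation

Let $a_\beta$ be the fraction of the $\beta$-segment through $x$ on which $U_\beta$ holds, with $a_\beta=0$ for inactive $\beta$. Put $\bar a_\beta=\Pr[U_\beta\mid\mathcal F_{\beta-1}]$. Averaging over $\xi_\beta$, and applying (8) to the events $A_\beta$, gives
$$\sum_\beta\mathbb E|a_\beta-\bar a_\beta|\le\sum_\beta\mathbb E\big|1_{U_\beta}-\Pr[U_\beta\mid\mathcal F_\beta]\big|\le2\zeta+2\theta\lesssim\eta G^{-3}. \tag{13}$$

Consider a $\beta$-segment that meets $U_\beta$. By (11) and (a), every point of $U_\beta$ lies in the initial interval on which $f_\beta$ is constant, within $r$ of its right end. Hence $a_\beta\le r$, and so $\bar a_\beta\le r$.

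Also by (11), $F$ takes a single value on $U_\beta\cup\{\xi_\beta<\gamma\}$ within this segment. Likewise $F^+$ takes a single value on $U_\beta\cup\{\xi_\beta>1-\gamma\}$. Define
$$\chi_\beta=\gamma^{-1}1\{\xi_\beta<\gamma\},\qquad\chi'_\beta=\gamma^{-1}1\{\xi_\beta>1-\gamma\}.$$
Then
$$\mathbb E[1_{U_\beta}(F-F^+)]=\mathbb E[a_\beta(\chi_\beta F-\chi_\beta'F^+)].$$

The events $U_\beta$ are disjoint. Sum over $\beta$ and replace $a_\beta$ by $\bar a_\beta$. By (10), Lemma 11 and (13), up to an error whose absolute value is $\lesssim\eta/G$, the quantity $\mathbb E[F-F^+]$ equals
$$\mathbb E\Big[F\sum_\beta\bar a_\beta(\chi_\beta-1)\Big]-\mathbb E\Big[F^+\sum_\beta\bar a_\beta(\chi'_\beta-1)\Big]+\mathbb E[A(F-F^+)], \tag{14}$$
where $A=\sum_\beta\bar a_\beta$. Note that $\mathbb EA\le P$.

The first two sums in (14) are sums of martingale differences. Each has second moment at most $\gamma^{-1}\sum_\beta\mathbb E\bar a_\beta^2\le rP/\gamma$. By (7) and concavity of the square root, the first two terms together have absolute value at most
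$$2\sqrt{rP/\gamma}\lesssim\eta G^{-1/2}.$$

For the last term, let $R_\beta$ be the event that $f(x)$ takes a light step at $\beta$ and at most $B$ light steps before it. At most $B+1$ of these events occur.

Take a $\beta$-segment containing a point $x\in U_\beta$. By (11), $f_{\beta-1}$ is constant to the left of $x$. It is also constant to the right, because any $y$ there satisfies
$$f_{\beta-1}(x)\le f_{\beta-1}(y)\le f_{\beta-1}(y^+)=f_{\beta-1}(x^+)=f_{\beta-1}(x).$$
On this segment, $f_\beta=f_\beta(x)$ where $\xi_\beta<\gamma$, and $f_\beta>f_\beta(x)$ where $\xi_\beta>1-\gamma/2$. Only one child is heavy, so $R_\beta$ covers at least a $\gamma/2$ fraction of the segment.

It follows that $\bar a_\beta\le(2r/\gamma)\Pr[R_\beta\mid\mathcal F_{\beta-1}]$. Hence, for every $\beta$,
$$\mathbb E\Big[\sum_{\beta'\ge\beta}\bar a_{\beta'}\,\Big|\,\mathcal F_{\beta-1}\Big]\le\kappa:=\frac{2r(B+1)}\gamma=O(G^{-3}).$$
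Therefore
$$\mathbb EA^2\le2\,\mathbb E\sum_\beta\bar a_\beta\sum_{\beta'\ge\beta}\bar a_{\beta'}\le2\kappa P .$$
Since $F\neq F^+$ with probability at most $P$, Cauchy–Schwarz gives
$$|\mathbb E[A(F-F^+)]|\le2\sqrt{2\kappa}\,P\lesssim\eta G^{-1/2}.$$
This proves (9), and with it Proposition 3. ∎
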